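\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{rem}[theorem]{Remark}

\newcommand{\mmp}{\mathbb{P}}
\newcommand{\me}{\mathbb{E}}
\newcommand{\mr}{\mathbb{R}}
\newcommand{\mc}{\mathbb{C}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}
\newcommand{\ov}{\overline}
\newcommand{\eps}{\varepsilon}
\newcommand{\vth}{\vartheta}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\Var}{\operatorname{Var}}

\begin{document}

\title{Exact rate of convergence of Gaussian multiplicative chaos and the glassy phase of complex chaos}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{quote}
\noindent{\footnotesize\textbf{SUMMARY.}} Let $W_t$ be the martingale or convolution approximation of a Gaussian multiplicative chaos in $\mr^d$ whose parameter has real part larger than half the critical value. In the subcritical phase we find the exact rate, in law and in $L_p$, at which $W_t$ approaches its limit. In the glassy phase of complex chaos we prove that the renormalized $W_t$ converges in law, as conjectured by Lacoin, Rhodes and Vargas. In both cases the limit is a stable noise whose intensity is the critical chaos. The planar Gaussian free field is covered.
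\end{quote}

\section{Introduction and main results}

We first recall how Gaussian multiplicative chaos is constructed. Let $\D\subset\mr^d$ be open, and let $X$ be a centered Gaussian random distribution on $\D$ with covariance
\begin{equation}\label{cov}
\log\frac1{|x-y|}+L(x,y),\qquad L\in H^\sigma_{\rm loc}(\D\times\D)\ \text{ for some }\sigma>d .
\end{equation}
Put $\ell(x):=L(x,x)$. The planar Dirichlet free field is an example in which $L$ is smooth. There are two standard ways to approximate $X$ by functions $X^{(t)}$.

In the \emph{convolution scheme}, $X^{(t)}:=X*\rho_{e^{-t}}$. Here $\rho$ is a smooth, even, compactly supported probability density and $\rho_\eps:=\eps^{-d}\rho(\cdot/\eps)$.

In the \emph{martingale scheme}, one takes a smooth, radial, nonnegative, positive definite function $k$ supported in the unit ball, with $k(0)=1$. Then $X^{(t)}:=X_t$ is the centered Gaussian field with
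\begin{equation}\label{star}
\me X_s(x)X_t(y)=K_{s\wedge t}(x-y),\qquad K_t(x):=\int_0^tk(e^ux)\,du .
\end{equation}
We call $X=X_\infty$ the \emph{star field}. It satisfies \eqref{cov} with smooth $L$ and constant $\ell$, because $K_\infty(x)+\log|x|={\rm const}+\int_0^1(1-k(vx))\,dv/v$.

Let $Y$ be an independent copy of $X$, approximated in the same way. Fix $\gamma\in\mc$ and $\beta\in\mr$, write $\E(G):=e^G/\me e^G$, and define
$$
W_t(f):=\int f(x)\,\E\big(\gamma X^{(t)}(x)+i\beta Y^{(t)}(x)\big)\,dx
$$
for complex-valued $f\in C_c(\D)$. This includes real chaos and both kinds of complex chaos found in the literature ($\beta=0$, or $\gamma$ real). Put
$$
a:=\sqrt{2d},\quad \alpha:=\re\gamma,\quad \tau:=\sqrt{(\operatorname{Im}\gamma)^2+\beta^2},\quad \vth:=\frac a\alpha,\quad \zeta:=\frac{\gamma^2-\beta^2}2 .
$$

For $\tau=0$ the martingale scheme gives Kahane's martingale \cite{Kah}, the Euclidean counterpart of the intrinsic martingale of a branching random walk (BRW). Alsmeyer, Iksanov, Polotsky and R\"osler \cite{AIPR} showed, under moment conditions, that for $1<p<2$ the exponential rate of $L_p$-convergence in a BRW is $\inf_{r\in[p,2]}m^{1/r}(r)$. Here $m(r)$ is the expected sum of the $r$-th powers of the weights. For chaos $m(r)$ corresponds to $e^{(r-1)(\gamma^2r/2-d)}$, and $m^{1/r}(r)$ is minimal at $r=\vth$. When $\vth<2$, that is $\alpha>a/2$, the error is produced by the extreme particles. Iksanov, Kolesko and Meiners \cite{IKM} found its limit law in a BRW, using the branching property and the convergence of the extremal process \cite{Mad17}. We know of no such result for chaos, where no tree is available.

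The same range of $\alpha$ contains the unresolved part of the phase diagram of complex chaos. This diagram was found on trees by Derrida, Evans and Speer \cite{DES} and studied for chaos by Lacoin, Rhodes and Vargas \cite{LRV}. Convergence in the subcritical phase I, in the white noise phase III and on the phase boundaries is due to \cite{LRV} and to Lacoin \cite{Lac1,Lac2,Lac3}. The glassy phase II, defined by $\alpha>a/2$ and $\alpha+\tau>a$, is the subject of a conjecture in \cite{LRV}. To our knowledge it has been treated only for branching Brownian motion \cite{MRV15,HK} and, for chaos, only when $\tau=0$ \cite{MRV16,BH1,BH2}.

We solve both problems by one argument. The limits involve the critical chaos, so we recall its properties (see \cite{DRSV1,DRSV2} for the star field and \cite{JSW,Pow} in general).

\begin{proposition}\label{crit}
The measures $\sqrt{\pi t/2}\,\E(aX^{(t)}(x))\,dx$ converge vaguely in probability to a random measure $\mu$ that does not depend on the scheme. Almost surely $\mu$ has full support and no atoms. For the star field and every cube $Q$, almost surely
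$$
\int_Q\E(aX_t)\,dx\to0\quad\text{and}\quad\int_Q(at-X_t)\,\E(aX_t)\,dx\to\mu(Q).
$$
\end{proposition}

Our normalization is $b_t:=e^{\gamma m_t-(d+\zeta)t}$, where $m_t:=at-\frac3{2a}\log(1+t)$. Thus
$$
|b_t|=(1+t)^{-3/(2\vth)}e^{-\kappa t},\qquad \kappa:=\frac{(a-\alpha)^2-\tau^2}2 .
$$
The \emph{exponent} $\Psi$ of an infinitely divisible complex random variable $S$ is defined by $\me e^{i\re(zS)}=e^{-\Psi(z)}$, $z\in\mc$. We say that random linear functionals $T_t$ \emph{have a stable limit} if, for some nonconstant such $S$,
\begin{equation}\label{scal}
\Psi(e^{\gamma u+i\beta v}z)=e^{au}\Psi(z)\qquad(u,v\in\mr,\ z\in\mc)
\end{equation}
and, for all $f\in C_c(\D)$ and all bounded random variables $V$,
\begin{equation}\label{conv}
\lim_{t\to\infty}\me\big[Ve^{i\re T_t(f)}\big]=\me\Big[V\exp\Big(-\int\Psi(fe^{-\zeta\ell})\,e^{d\ell}\,d\mu\Big)\Big].
\end{equation}
By linearity, \eqref{conv} gives joint convergence in law of the fields and of finitely many $T_t(f_j)$.

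\begin{theorem}[Phase I]\label{main1}
Suppose $\alpha>a/2$ and $\alpha+\tau<a$. In the convolution scheme suppose also that $L$ is smooth and $\kappa<2$; the latter is automatic if $d\le8$. Then $W_t(f)$ has an $L_1$-limit $W(f)$, and $T_t:=(W_t-W)/b_t$ has a stable limit. For $0<p<\vth$ and $f\ne0$ there is $C\in(0,\infty)$ such that
$$
\|W(f)-W_t(f)\|_p\ \sim\ C\,t^{-3/(2\vth)}e^{-\kappa t}.
$$
\end{theorem}

\begin{rem}\rm
For real chaos, that is $\tau=0$ and $\sqrt{d/2}<\gamma<\sqrt{2d}$, and for $f\ge0$, the theorem says that
$$
t^{\frac{3\gamma}{2\sqrt{2d}}}\,e^{(\sqrt{2d}-\gamma)^2t/2}\big(W_t(f)-W(f)\big)\ \overset{d}{\to}\ \Big(\int f^\vth e^{(d-\vth\zeta)\ell}\,d\mu\Big)^{1/\vth}S ,
$$
where $S$ is real, nondegenerate, strictly $\vth$-stable and independent of $X$.
\end{rem}

\begin{theorem}[Phase II]\label{main2}
Suppose $\alpha>a/2$ and $\alpha+\tau>a$. Then, in both schemes, $T_t:=W_t/b_t$ has a stable limit. For $0<p<\vth$ and $f\ne0$, $\|T_t(f)\|_p$ tends to a limit in $(0,\infty)$.
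\end{theorem}

In both theorems $\Psi$ depends only on $d,\gamma,\beta$ and on $\rho$ or $k$. In particular, in the convolution scheme it does not depend on $L$.

\begin{rem}\rm
If $\beta\ne0$, then \eqref{scal} forces $\Psi(z)=c|z|^\vth$ with $c>0$. Let $\gamma$ be real. By Theorem \ref{main2} and the bound \eqref{bound} below,
$$
\big(\log\tfrac1\eps\big)^{\frac{3\gamma}{2\sqrt{2d}}}\,\eps^{\gamma\sqrt{2d}-d}\,e^{\gamma X*\rho_\eps+i\beta Y*\rho_\eps}\,dx
$$
converges to an isotropic $\vth$-stable noise with control measure proportional to $e^{d\ell}\mu$. Equivalently, the limit is a complex white noise whose intensity is an atomic $\vth/2$-stable random measure over the critical chaos. This is the limit conjectured in \cite{LRV}. We do not treat rates of convergence for $\alpha\le a/2$ or on the boundary $\alpha+\tau=a$.
\end{rem}

As in \cite{AIPR}, martingale increments are estimated through fractional moments of sums of squared weights. A sharp form of this estimate (Lemma \ref{mom}) shows that only the scales close to $t$ contribute. Their contribution is a sum of local functionals of the field around its highest points, and Proposition \ref{local} gives the limit of such sums.

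\section{Size-biasing and the spine}

Until the last step of Section 4, $X$ is the star field. Let $\F_t$ be generated by $(X_s,Y_s)_{s\le t}$. By \eqref{star}, $((X_{s+u}-X_s)(e^{-s}\cdot))_{u\ge0}$ is a copy of $(X_u)_{u\ge0}$ that is independent of $\F_s$ and has range of dependence at most $1$. The letters $c,C$ denote positive constants that may change.

Put $a_t:=m_t/t$. Since $m$ is convex and $m_0=0$, we have for $s\le t$
\begin{equation}\label{at}
m_s\le a_ts,\qquad e^{(d-a_t^2/2)s}\le e^{a(a-a_t)s}\le(1+s)^{3/2}.
\end{equation}
Also $e^{(d-a_t^2/2)t}\sim t^{3/2}$. Fix $x$ and a large $t$, and let $d\wh\mmp:=\E(a_tX_t(x))\,d\mmp$. Under $\wh\mmp$ the \emph{spine}
$$
B_s=B_s(x):=a_ts-X_s(x),\qquad s\le t,
$$
is a standard Brownian motion. For $\Xi\ge0$ and $r\le t$,
\begin{equation}\label{mto}
e^{dt}\,\me[\Xi\,|\,\F_r]=\E(a_tX_r(x))\,e^{(d-a_t^2/2)t}\,\wh\me[e^{a_tB_t}\Xi\,|\,\F_r].
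\end{equation}

The transition density of Brownian motion killed at $0$ satisfies
\begin{equation}\label{kill}
p_t(u,v)\le\sqrt{2/\pi}\,uv\,t^{-3/2},
\end{equation}
with asymptotic equivalence for fixed $u,v$. Given survival and the endpoints, the path is a three-dimensional Bessel bridge $R$. It is the norm of a Brownian bridge in $\mr^3$ from a point of norm $u$ to a random point of norm $v$. Hence, for bounded $u,v$, for $t\ge1$ and all $q$,
\begin{equation}\label{bes}
\|R_s-R_{s'}\|_q\le C_q(1+|s-s'|),\qquad \mmp(R_s\le y)\le Cy^3(s\wedge(t-s))^{-3/2}.
\end{equation}
As $t\to\infty$, $R_{t-\cdot}$ converges in law on compact intervals to a three-dimensional Bessel process started at $v$.

The field $Z_s(z):=X_s(x+z)-\int_0^sk(e^uz)\,dX_u(x)$ is uncorrelated with $X_\cdot(x)$ and hence independent of it. So it is unaffected by a change of the law of the spine. Integration by parts gives
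\begin{equation}\label{dec}
\begin{split}
X_s(x+z)-X_s(x)={}&Z_s(z)+(k(z)-1)X_s(x)\\
&+\int_0^s(X_s(x)-X_u(x))\,\partial_uk(e^uz)\,du .
\end{split}
\end{equation}
Here $|k(z)-1|\le C|z|$ and $|\partial_uk(e^uz)|\le Ce^u|z|$. Put
$$
O_s:=\sup_{|z|\le3e^{-s}}|X_s(x+z)-X_s(x)| .
$$

\begin{lemma}\label{osc}
Every moment of $O_s$ is bounded uniformly in $s$. This stays true, uniformly, if the law of $X_\cdot(x)$ is replaced by any law with $\|X_s(x)-X_u(x)\|_q\le C_q(1+s-u)$ for all $q$ and $u\le s$.
\end{lemma}

\begin{proof}
Each derivative of positive order of $X_s(x+e^{-s}\cdot)$ has bounded variance, so the first claim follows from Sobolev's inequality. By \eqref{dec}, $\sup_{|z|\le3e^{-s}}|Z_s(z)|$ then has bounded moments. A second use of \eqref{dec} gives the second claim.
\end{proof}

\section{Auxiliary results}

Call a continuous centered Gaussian field $G$ \emph{admissible at scale $t$} if $|\me G(x)G(y)-K_t(x-y)|\le C_0$ for all $x,y$. The constant $C_0$ will never depend on $t$. The next lemma bounds the analogue of the quantities $s_n(r)$ of \cite{AIPR}. For related estimates see \cite{HuShi,Mad17} and, for the maximum, \cite{Aco,Mad15}.

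\begin{lemma}\label{mom}
Let $0<q<a<p$ and let $Q$ be a cube. Uniformly in $t\ge0$ and in $G$ admissible at scale $t$,
$$
\me\Big(e^{dt}\int_Qe^{p(G-m_t)}dx\Big)^{q/p}\le C\qquad\text{and}\qquad \me\,e^{q(\sup_QX_t-m_t)}\le C .
$$
\end{lemma}

\begin{proof}
For the first bound we may take $Q=[0,1]^d$ and $t=n\log2$ with $n$ large. Consider the BRW $(G_v)$ indexed by the dyadic subcubes of $Q$, with independent $N(0,\log2)$ steps. Its $n$-th generation, viewed as a field on $Q$, has variance $t$ and covariance at most $K_t(x-y)+C$. Add an independent Gaussian constant to $G$ and apply Kahane's convexity inequality \cite{Kah} to the concave function $y^{q/p}$. It then suffices to bound
$$
\me\Big(\sum_{|v|=n}e^{-pB(v)}\Big)^{q/p},\qquad B(v):=a_t|v|\log2-G_v .
$$
By monotonicity of $\ell^p$-norms and of moments, we may assume $\theta:=q/p>2/3$.

Let $(S_j)$ be a centered random walk with $N(0,\log 2)$ steps. For $c>0$,
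$$
\me\big[e^{-cS_j};\ \min\nolimits_{i\le j}S_i\ge0\big]\le C(j+1)^{-3/2},
$$
see \cite[Proposition 2.1]{ABKV}. Put $\pi_j:=2^{(d-a_t^2/2)j}(j+1)^{-3/2}$. By \eqref{at},
$$
\pi_j\le C\quad\text{and}\quad\pi_j\pi_{n-j}\le C(1+j\wedge(n-j))^{-3/2}.
$$

Group the vertices $v$ according to the ancestor $u$ at which $B$ is minimal along the path to $v$. For $|u|=j$, let $\Sigma_u$ be the sum of $e^{-p(B(v)-B(u))}$ over the descendants $v$ in generation $n$ such that $B\ge B(u)$ between $u$ and $v$. The change of measure \eqref{mto} and $p>a\ge a_t$ give $\me\Sigma_u\le C\pi_{n-j}$. Since $a_t-q\ge c$, the same change of measure and time reversal give
$$
\me\sum_{|u|=j}e^{-qB(u)}\1\{B\ge B(u)\text{ on the path to }u\}\le C\pi_j .
$$
By subadditivity of $y^\theta$, independence and Jensen's inequality, the moment in question is at most
$$
C\sum_{j=0}^n\pi_j\pi_{n-j}^\theta\le C\sum_{j=0}^n(\pi_j\pi_{n-j})^\theta\le C .
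$$

For the second bound put $h:=X_t(e^{-t}\cdot)-m_t$. On each unit cube,
$$
\sup e^{ph}\le C\sum_{|\mathbf j|\le d}\int|\partial^{\mathbf j}e^{ph}|\le C\sum_{1\le|\mathbf j|\le d}\ \sum_\pm\int e^{p(h\pm\partial^{\mathbf j}h)} .
$$
The fields $X_t\pm e^{-|\mathbf j|t}\partial^{\mathbf j}X_t$ are admissible, because $|\partial^{\mathbf j}K_t|\le Ce^{|\mathbf j|t}$ for $\mathbf j\ne0$. Sum over unit cubes covering $e^tQ$ and use the first bound.
\end{proof}

By L\'evy's reflection inequality it follows that, for $q<a$,
\begin{equation}\label{tail}
\mmp\Big(\sup_{s\le n}\sup_QX_s>m_n+y\Big)\le Ce^{-qy}.
\end{equation}
Summing over $n$ with $q>2a/3$ shows that $\sup_{s\geq0}\sup_Q(X_s-as)<\infty$ a.s. For $A>0$ put
\begin{gather*}
E_x^A:=\{B_s(x)\ge-A\text{ for all }s\le t\},\\
D_r^A(x):=(A+ar-X_r(x))\,\E(aX_r(x))\,\1\{X_s(x)\le as+A\text{ for all }s\le r\},
\end{gather*}
and $\mu_r^A(Q):=\int_QD_r^A\,dx$. Then $\me D_r^A(x)=A$. By Proposition \ref{crit}, $\mu_r^A(Q)\to\mu(Q)$ as $r\to\infty$ on an event whose probability tends to $1$ as $A\to\infty$. Finally, write $w(s):=(s\wedge(t-s))^{1/10}$.

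\begin{lemma}\label{bar}
Let $M\ge0$, and let $N_t^A$ be $e^{dt}$ times the volume of the set of $x\in Q$ for which $X_t(x)\ge m_t-M$ and $E_x^A$ fails. Then
$$\lim_{A\to\infty}\limsup_{t\to\infty}\me[1\wedge N_t^A]=0.$$
\end{lemma}

\begin{proof}
By \eqref{at}, \eqref{tail} and a union bound over unit time intervals, the event
$$
\mathcal B:=\{B_s(x)\ge-A_0-w(s)\text{ for all }s\le t,\ x\in Q\}
$$
has probability at least $1-Ce^{-cA_0}$. For a Brownian motion on $[0,t]$, let $s$ be the time of the minimum, $-u$ the minimum and $v-u$ the final value. The density of $(s,u,v)$ is at most $uv(s(t-s))^{-3/2}$, see \cite[Section 2.8]{KS}. On $\mathcal B$, a point counted by $N_t^A$ has $A<u\le A_0+w(s)$ and $v\le u+M$. So for $A>A_0$, \eqref{mto} gives
$$
\me[N_t^A;\mathcal B]\le Ce^{aM}\int_{(A-A_0)^{10}}^\infty(A_0+M+s^{1/10})^4s^{-3/2}\,ds .
$$
Let $A\to\infty$ and then $A_0\to\infty$.
\end{proof}

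We now describe the field near its high points. For each $t$ let $\xi_t$ be a continuous stationary $\mc^2$-valued random field that is $\F_\infty$-measurable and independent of $\F_t$. We assume that it has finite range of dependence and that its law does not depend on $t$. The \emph{configuration at $x$} is
$$
\omega_{t,x}:=\big(X_t(x+e^{-t}\cdot)-m_t,\ \beta Y_t(x+e^{-t}\cdot),\ \xi_t(e^tx+\cdot)\big).
$$
Configurations $\omega=(h,\phi,\xi)$ carry the topology of locally uniform convergence, and $\phi$ is taken modulo constants in $2\pi\mathbb Z$. Put $\sigma_{u,v}\omega:=(h+u,\phi+\beta v,\xi)$.

A \emph{test functional} is a bounded continuous function of $\omega$ that depends only on the restriction of $\omega$ to some ball and vanishes on $\{h(0)\le-M\}$ for some $M\ge 0$. Put
$$
U_t(f,\Phi):=e^{dt}\int f(x)\,\Phi(\omega_{t,x})\,dx .
$$
For a test functional and a bounded $f$ with bounded support, these variables are tight by Lemma \ref{mom}.

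The following proposition is close in content to the descriptions of extremal clusters by Biskup and Louidor \cite{BL} and by Bertacco and Hairer \cite{BH1}, and the barrier method goes back to \cite{Bra,Aid,Mad15}. We need a version with phases and marks. We prove it directly, by turning a Palm identity into a differential equation for the Laplace transform.

\begin{proposition}\label{local}
To each test functional $\Phi\ge0$ corresponds a number $\Lambda(\Phi)\in[0,\infty)$ with the following properties.
\begin{itemize}
\item[(a)] For finitely many disjoint cubes $Q_j$, test functionals $\Phi_j\ge0$ and bounded $V$,
$$
\me\big[Ve^{-\sum_jU_t(\1_{Q_j},\Phi_j)}\big]\to\me\big[Ve^{-\sum_j\Lambda(\Phi_j)\mu(Q_j)}\big].
$$
\item[(b)] $\Lambda(\Phi\circ\sigma_{u,v})=e^{au}\Lambda(\Phi)$.
\item[(c)] There is $\omega_0$ such that $\Phi(\omega_0)>0$ implies $\Lambda(\Phi)>0$.
\end{itemize}
\end{proposition}

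\begin{proof}
Write $U:=\sum_jU_t(\1_{Q_j},\Phi_j)$, and let $U^A$ be the same integral with the extra factor $\1_{E_x^A}$. Fix $A$, and an $M$ that works for all $\Phi_j$. Let $x$ be interior to $Q_j$ and $r\ge4$. Split the integral $U$ as $U_1+U_2+U_3$, according to whether the distance to $x$ lies in $[0,e^{r-t}]$, in $(e^{r-t},3e^{-r}]$ or in $(3e^{-r},\infty)$. Below, $\eps_r$ denotes quantities that do not depend on $x$ or $\lambda$ and tend to $0$ as $r\to\infty$.

\medskip\noindent{\sc Step 1}. \emph{Intermediate distances.} We claim that
\begin{equation}\label{mid}
\limsup_{t\to\infty}e^{dt}\,\mmp(E_x^A,\ B_t\le M,\ U_2\ne0)\le\eps_r .
\end{equation}
By \eqref{mto} and \eqref{kill}, $e^{dt}\mmp(E_x^A,B_t\le M)\le C$. So it suffices to bound the probability of $\{U_2\ne0\}$ when $A+B$ is a Bessel bridge from $A$ to some $v\le A+M$.

The relevant $z$ are covered by the annuli $e^{-n}\le|z|\le e^{1-n}$ with integer $n\in[r-2,t-r+1]$. On the $n$-th annulus $(X_t-X_n)(x+z)=Z_t(z)-Z_n(z)$. Let $J_n+m_{t-n}$ be the supremum of this field there. Then $J_n$ is independent of the spine, and $\mmp(J_n>y)\le Ce^{-cy}$ by scaling and Lemma \ref{mom}. Since $a_tn+m_{t-n}\le m_t$, on this annulus
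$$
X_t(x+z)-m_t\le-B_n+O_n+J_n .
$$
Thus $U_2\ne0$ requires, for some $n$, that $B_n\le M+2w(n)$ or $O_n>w(n)$ or $J_n>w(n)$. By \eqref{bes} and Lemma \ref{osc}, this has probability at most
$$C\sum_n(n\wedge(t-n))^{-6/5}\le Cr^{-1/5}.$$

\medskip\noindent{\sc Step 2}. \emph{Removing a small ball.} We claim that
\begin{equation}\label{ball}
\limsup_{t\to\infty}\me[D_r^A(x);\,U\ne U_3]\le\eps_r .
\end{equation}
Under $A^{-1}D_r^A(x)\,d\mmp$, the process $R_s:=A+as-X_s(x)$, $s\le r$, is a three-dimensional Bessel process. Since $m_t-m_{t-r}\to ar$,
$$
\sup_{|z|\le3e^{-r}}X_t(x+z)-m_t\le A-R_r+O_r+J+o(1),
$$
where $J$ is independent of $\F_r$ and $\mmp(J>y)\le Ce^{-cy}$. Now $O_r$ is tight by Lemma \ref{osc}, while $R_r\to\infty$ in probability. This proves \eqref{ball}.

\medskip\noindent{\sc Step 3}. \emph{The cluster.} Condition on $\F_r$, on $E_x^A$ and on $A+B_t=v$. We claim that $\omega_{t,x}$ converges in law to a configuration $\omega$ with independent components, whose law does not depend on $\F_r$.

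Apply \eqref{dec} with $s=t$ and $z=e^{-t}y$, and reverse time. The first component converges to
\begin{equation}\label{h}
h(y)=A-v-\int_0^\infty(as+R_s-v)\,\partial_sk(e^{-s}y)\,ds+Z^*(y).
\end{equation}
Here $R$ is a Bessel process started at $v$, and $Z^*$ is an independent smooth centered Gaussian field with covariance
$$\int_0^\infty\big[k(e^{-s}(y-y'))-k(e^{-s}y)k(e^{-s}y')\big]\,ds.$$
Indeed, large $s$ contribute uniformly little by \eqref{bes} and $|\partial_sk(e^{-s}y)|\le C|y|e^{-s}$, and $Z_r(e^{-t}\cdot)\to0$.

For the second component, split $Y_t=Y_{t/2}+(Y_t-Y_{t/2})$. On the scale $e^{-t}$ the first summand is asymptotically constant, and its conditional variance tends to $\infty$. The spatial increments of the second summand converge in law. So for $\beta\ne0$ the limit $\phi$ exists and its law is invariant under adding constants. For $\beta=0$ we have $\phi=0$. The third component has a fixed law. This proves the claim.

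For $\lambda\ge0$ define
$$
c_{A,r}(\lambda,\Phi):=\sqrt{\tfrac2\pi}\int_0^\infty ve^{a(v-A)}\,\me_v\Big[\Phi(\omega)\,e^{-\lambda\int_{|y|\le e^r}\Phi(\omega(y+\cdot))\,dy}\Big]dv .
$$
Only $v\le A+M$ contributes. By the claim, \eqref{mto} and \eqref{kill},
\begin{equation}\label{near}
e^{dt}\,\me\big[\1_{E_x^A}\Phi_j(\omega_{t,x})e^{-\lambda U_1}\,\big|\,\F_r\big]\to c_{A,r}(\lambda,\Phi_j)\,D_r^A(x)
\end{equation}
a.s. The convergence also holds in $L_1$, because the left side is at most $C(A+ar+|X_r(x)|)e^{a|X_r(x)|}$. As $r\to\infty$, $c_{A,r}$ decreases to a limit $c_A$. By \eqref{h} and the invariance of $\phi$,
\begin{equation}\label{shift}
c_A(\lambda,\Phi\circ\sigma_{u,v})=e^{au}c_{A+u}(\lambda,\Phi)\qquad(A+u>0).
\end{equation}

\medskip\noindent{\sc Step 4}. \emph{The differential equation.} Put
$$
\psi(\lambda):=\me[e^{-\lambda U}|\F_r],\qquad C_r(\lambda):=\sum_jc_{A,r}(\lambda,\Phi_j)\,\mu_r^A(Q_j)\ \ge0 .
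$$
For large $t$, $U_3$ is conditionally independent of $(\1_{E_x^A},\Phi_j(\omega_{t,x}),U_1)$ given $\F_r$, by the finite ranges of dependence. Write $\me[U^Ae^{-\lambda U}|\F_r]$ as an integral over $x$. In the integrand drop $U_2$ by \eqref{mid}, factorize, apply \eqref{near}, and replace $U_3$ by $U$ using \eqref{ball}. All terms are bounded in $L_1$ uniformly in $x,t,\lambda$. Hence
\begin{equation}\label{palm}
\limsup_{t\to\infty}\me\,\big|\me[U^Ae^{-\lambda U}|\F_r]-C_r(\lambda)\psi(\lambda)\big|\le\eps_r .
\end{equation}
For $\lambda\ge1/n$ we have $-\psi'(\lambda)=\me[Ue^{-\lambda U}|\F_r]$ and $(U-U^A)e^{-\lambda U}\le(U-U^A)\wedge n$. Because $C_r\ge0$,
$$
\Big|\psi(1)-\psi(1/n)\,e^{-\int_{1/n}^1C_r}\Big|\le\int_{1/n}^1|\psi'+C_r\psi|\,d\lambda .
$$
Let $|V|\le1$ be $\F_{r_0}$-measurable for some $r_0$. Letting $t\to\infty$ and then $r\to\infty$, we obtain
\begin{align*}
\limsup_{t\to\infty}&\Big|\me[Ve^{-U}]-\me\Big[V\exp\Big(-\sum_j\mu(Q_j)\int_{1/n}^1c_A(\lambda,\Phi_j)\,d\lambda\Big)\Big]\Big|\\
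&\le\sup_t\me[1\wedge(U/n)]+\limsup_{t\to\infty}\me[(U-U^A)\wedge n]\\
&\qquad+\mmp\big(\mu_r^A(Q_j)\not\to\mu(Q_j)\text{ for some }j\big).
\end{align*}
By tightness and Lemma \ref{bar}, the right side tends to $0$ if $n\to\infty$ and $A=A_n$ grows fast enough.

Take one cube $Q$, $V=1$ and $\Lambda_n:=\int_{1/n}^1c_{A_n}(\lambda,\Phi)\,d\lambda$. Then $\me e^{-U}$ and $\me e^{-\mu(Q)\Lambda_n}$ converge to the same limit, which is positive by tightness. As $\mu(Q)>0$, $\Lambda_n$ has a finite limit $\Lambda(\Phi)$, and this limit is the same for all sufficiently fast sequences $A_n$. This gives (a), first for the above $V$ and then by approximation for all bounded $V$. Part (b) follows from \eqref{shift}.

If $\Lambda(\Phi)=0$, then $U\to0$ in probability, and \eqref{palm} yields $c_{A,r}(\lambda,\Phi)A|Q|\le\eps_r$ for all $\lambda>0$. Let $\lambda\to0$ and then $r\to\infty$ to get $c_A(0,\Phi)=0$. So (c) holds for any $\omega_0$ in the support of the nonzero measure $\Phi\mapsto c_1(0,\Phi)$.
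\end{proof}

Write $T_t\Rightarrow\Psi$ if $\Psi$ is the exponent of a possibly constant infinitely divisible variable and
$$
\me[Ve^{i\re T_t(f)}]\to\me\big[Ve^{-\int\Psi(f)\,d\mu}\big]
$$
for all bounded $V$ and all step functions $f$, by which we mean finite linear combinations of indicators of dyadic cubes. This relation determines $\Psi$.

\begin{lemma}\label{clos}
{\rm(a)} For a complex test functional $F$ we have $U_t(\cdot,F)\Rightarrow\Psi_F$ for some $\Psi_F$, and $\Psi_{F\circ\sigma_{u,v}}=e^{au}\Psi_F$.

{\rm(b)} Suppose that $T_t^n\Rightarrow\Psi_n$ for each $n$, and that for all step functions $f$
$$\lim_{n\to\infty}\limsup_{t\to\infty}\me[1\wedge|T_t(f)-T_t^n(f)|]=0.$$
Then $\Psi_n$ converges to some $\Psi$, and $T_t\Rightarrow\Psi$.
\end{lemma}

\begin{proof}
(a) Write $F=\Phi_1-\Phi_2+i(\Phi_3-\Phi_4)$ using positive and negative parts. By tightness and Proposition \ref{local}, the vector $(U_t(\1_Q,\Phi_l))_{l\le4}$ converges stably in the sense of R\'enyi. Its limit has conditional Laplace transform $e^{-\mu(Q)\Lambda(\sum_l\lambda_l\Phi_l)}$. Since $\mu(Q)$ is positive and tends to $0$ as $Q$ shrinks, $\Lambda(\sum_l\lambda_l\Phi_l)$ is the Laplace exponent of a subordinator $(S^1,\dots,S^4)$. The limits for disjoint cubes are conditionally independent. So the exponent of $S^1_1-S^2_1+i(S^3_1-S^4_1)$ has the required properties.

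(b) Let $S^n$ be a L\'evy process with exponent $\Psi_n$, independent of $\mu$. The laws of $S^n_{\mu(Q)}$ form a Cauchy sequence in the Prokhorov metric. Hence $\sup_n\me g(|S^n_{\mu(Q)}|)<\infty$ for some $g\ge0$ that tends to $\infty$. We may therefore pick $c_n$ in a compact subset of $(0,\infty)$ such that $(S^n_{c_n})$ is tight. Thus every subsequence of $(\Psi_n)$ has a further subsequence converging to an exponent $\Psi$. For any such limit $T_t\Rightarrow\Psi$, so the limit is unique.
\end{proof}

\section{Proofs of Theorems \ref{main1} and \ref{main2}}

The two theorems are proved together. Steps 1--3 deal with the star field in both schemes, and Step 4 with general fields. Along the way we show that, for $p<\vth$, for $f$ supported in a fixed compact set and for large $t$,
\begin{equation}\label{bound}
\|T_t(f)\|_p\le C\|f\|_\infty .
\end{equation}
Together with \eqref{conv}, this gives convergence of all moments of order $p<\vth$. The limits are positive for $f\ne0$, because $\re\Psi\not\equiv0$ and $\mu$ has full support. For $p<1$, triangle inequalities below are applied to $\|\cdot\|_p^p$.

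\medskip\noindent{\sc Step 1}. \emph{Moment bounds and reduction to the scales near $t$.}

\smallskip\noindent
Let $f$ be measurable with $|f|\le\1_Q$. Put $H_s:=\gamma X_s+i\beta Y_s$ and $\ov W_s:=\int f\E(H_s)\,dx$. Let $X_s^t:=\me[X^{(t)}|\F_s]$, define $Y_s^t$ and $H_s^t$ likewise, and put
$$W_{s,t}:=\me[W_t(f)|\F_s]=\int f\E(H_s^t)\,dx.$$
For $s\le t$ let
$$\eps:=e^{-2(t-s)},\qquad\Delta:=(X_s^t-X_s)/\eps,\qquad\Delta':=(Y_s^t-Y_s)/\eps.$$
In the martingale scheme $\Delta=\Delta'=0$. In the convolution scheme we use Taylor's formula, the evenness of $\rho$ and $|\partial^{\mathbf j}K_s|\le Ce^{|\mathbf j|s}$. They show that the covariances of $\Delta$ with itself and with $X_s$ are uniformly bounded. Hence $X_s+c\Delta+c'\Delta'$ is admissible at scale $s$ for bounded real $c,c'$.

Let $g$ be an $\F_s$-measurable function. Let $\xi$ be a centered field that is independent of $\F_s$, has variance at most $v^2$ and is uncorrelated at distances above $Ce^{-s}$. Then
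\begin{equation}\label{sq}
\me\Big[\Big|\int g\xi\,dx\Big|^2\,\Big|\,\F_s\Big]\le Cv^2e^{-ds}\int|g|^2dx .
\end{equation}
Suppose that $|g|$ is at most a bounded number of terms $C|b_s|e^{ds}e^{\alpha(G-m_s)}\1_Q$ with admissible $G$. This holds for $g=f\E(H_s)$ and $g=f\E(H_s^t)$. Since $p\alpha<a<2\alpha$, Jensen's inequality and Lemma \ref{mom} give $\|\int g\xi\,dx\|_p\le Cv|b_s|$.

Let $s\le s'\le s+1$, and take
$$\xi=\E(H_{s'}-H_s)-1,\qquad\xi^t=\E(H^t_{s'}-H^t_s)-1,$$
or, for $s=t$, the field $\E(H^t_\infty-H^t_t)-1$. We obtain
\begin{equation}\label{inc}
\begin{gathered}
\|\ov W_{s'}-\ov W_s\|_p\le C|b_s|,\qquad \|W_t(f)-W_{t,t}\|_p\le C|b_t|,\\
\|W_{s',t}-W_{s,t}\|_p\le C|b_s|\quad(s'\le t).
\end{gathered}
\end{equation}
For $s'\le t$ we also have $\|\xi^t(x)-\xi(x)\|_2\le C\eps$ and
$$|\E(H_s^t)-\E(H_s)|\le C\eps\,|\E(H_s)|\,e^{C|\Delta|+C|\Delta'|}.$$
Write $\E(H_s^t)\xi^t-\E(H_s)\xi=(\E(H_s^t)-\E(H_s))\xi^t+\E(H_s)(\xi^t-\xi)$ and apply the same estimate to both terms. This gives
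\begin{equation}\label{inc2}
\|(W_{s',t}-\ov W_{s'})-(W_{s,t}-\ov W_s)\|_p\le Ce^{-2(t-s)}|b_s| .
\end{equation}
Note that $W_{0,t}=\ov W_0=\int f\,dx$ and $|b_s/b_t|\le(1+|t-s|)^{3/(2\vth)}e^{\kappa(t-s)}$. For fixed $n$ put $s:=t-n$. We distinguish three cases.

\smallskip\noindent{\sc Case A}. \emph{Phase I.} Here $\kappa>0$ and $\vth>1$. By \eqref{inc}, $\ov W_u$ has an $L_p$-limit $W(f)$, and $\|W(f)-\ov W_u\|_p\le C|b_u|$. In the martingale scheme $W_{s,t}=\ov W_s$. In the convolution scheme, \eqref{inc2} and $\kappa<2$ give $\|W_{s,t}-\ov W_s\|_p\le Ce^{-cn}|b_t|$. Put
$$T_t^n(f):=\big[(W_t(f)-W_{s,t})-(\ov W_{t+n}-\ov W_s)\big]/b_t .$$

\smallskip\noindent{\sc Case B}. \emph{Phase II with $\alpha\le a$.} Here $\kappa<0$, so \eqref{inc} gives $\|W_{s,t}\|_p\le Ce^{-cn}|b_t|$. Put $T_t^n(f):=(W_t(f)-W_{s,t})/b_t$.

\smallskip\noindent{\sc Case C}. \emph{$\alpha>a$.} Here $|T_t(f)|\le Ce^{dt}\int_Qe^{\alpha(X^{(t)}-m_t)}dx$, and $X^{(t)}$ is admissible at scale $t$. So Lemma \ref{mom} applies directly. Put $T_t^n:=T_t$.

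\smallskip
In all cases we have shown \eqref{bound} and
\begin{equation}\label{red}
\|T_t(f)-T_t^n(f)\|_p\le Ce^{-cn}.
\end{equation}

\medskip\noindent{\sc Step 2}. \emph{Convergence.}

\smallskip\noindent
Fix $n$. Let $\nu:=\rho_{e^{-n}}$ in the convolution scheme and $\nu:=\delta_0$ in the martingale scheme. Define the marks $\xi_s=(\xi^1,\xi^2)$ by
$$
\xi^1(e^sx):=\E(H_\infty^t-H_s^t)(x)-1,\qquad \xi^2(e^sx):=\E(H_{t+n}-H_s)(x)-1 ,
$$
except that $\xi^2:=0$ in Cases B and C, and the term $-1$ in $\xi^1$ is omitted in Case C. By scaling, they satisfy the assumptions of Section 3.

For $\omega=(h,\phi,\xi)$ put $\Gamma:=\gamma h+i\phi$. At $\omega=\omega_{s,x}$ we have
\begin{equation}\label{loc}
\E(H_s^t(x))=b_se^{ds}e^{\zeta(s-\Var X_s^t)}e^{\Gamma*\nu(0)},\qquad \E(H_s(x))=b_se^{ds}e^{\Gamma(0)} .
\end{equation}
In the convolution scheme
$$s-\Var X_s^t=\int_n^t\big(1-k*\rho_{e^{-u}}*\rho_{e^{-u}}(0)\big)\,du,$$
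which converges as $t\to\infty$. So in both schemes $e^{\zeta(s-\Var X_s^t)}b_s/b_t$ and $b_s/b_t$ have nonzero limits $z_1$ and $z_2$. By the bounds of Step 1, $T_t^n(f)-U_s(f,F)\to0$ in probability, where
$$
F(\omega):=z_1e^{\Gamma*\nu(0)}\xi^1(0)-z_2e^{\Gamma(0)}\xi^2(0).
$$
Observe that $F\circ\sigma_{u,v}=e^{\gamma u+i\beta v}F$.

Let $\chi(y):=0\vee(y\wedge1)$, and approximate $F$ by the test functionals
$$F_j:=F\,\chi(h(0)+j)\,\chi(j-|F|).$$
The second cutoff changes $U_s(f,F)$ by at most $U_s(\1_Q,|F|^2)/(j-1)$. The numerator is tight, as one sees by conditioning on $\F_s$ and using Lemma \ref{mom}.

The first cutoff is $\F_s$-measurable and acts only where $h(0)\le1-j$. In Cases A and B choose $\eta>0$ with $2\alpha-\eta>a$. By \eqref{sq}, the resulting error has conditional second moment at most
$$
Ce^{-\eta j}e^{ds}\int_Q\big(e^{2\alpha(X_s^t-m_s)}+e^{2\alpha(X_s-m_s)}\big)e^{-\eta(X_s-m_s)}\,dx .
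$$
The field $(2\alpha X_s^t-\eta X_s)/(2\alpha-\eta)$ is admissible, so this is $e^{-\eta j}$ times a tight variable. In Case C use the conditional first absolute moment, with $\alpha$ in place of $2\alpha$.

The same estimates show that $F_j\circ\sigma_{u,v}$ approximates $e^{\gamma u+i\beta v}F$. By Lemma \ref{clos}, $T_t^n\Rightarrow\Psi_n$ for an exponent $\Psi_n$ that satisfies \eqref{scal}. By \eqref{red} and Lemma \ref{clos}(b), $T_t\Rightarrow\Psi^*$, and $\Psi^*$ satisfies \eqref{scal} too. The bound \eqref{bound} extends the convergence to continuous $f$. As $\ell$ is constant, \eqref{conv} holds with $\Psi(z):=e^{-d\ell}\Psi^*(e^{\zeta\ell}z)$.

\medskip\noindent{\sc Step 3}. \emph{The limit is not degenerate.}

\smallskip\noindent
Suppose that $S$ is constant. Since $(\gamma,\beta)\ne(a,0)$, \eqref{scal} forces $S=0$. So $T_t(f)\to0$ in probability for $f=\1_{[-1,2]^d}$. We obtain a contradiction by perturbing the field near one high point.

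Use the notation of Step 2, with $n=0$ in phase I and $n=1$ in phase II. Put
$$
(k_1,k_2):=\begin{cases}(0,K_1)&\text{in phase I, martingale scheme},\\(K_1*\nu,K_1)&\text{in phase I, convolution scheme},\\(K_1*\nu*\nu,0)&\text{in phase II}.\end{cases}
$$
For real $\lambda$ let $g_l:=e^{\gamma\lambda k_l}-1$ and
$$
I_\lambda(\omega):=z_1\int e^{\Gamma*\nu}g_1\,dy-z_2\int e^{\Gamma}g_2\,dy .
$$
Both $k_l$ are nonnegative and compactly supported. One of them ($k_2$ in phase I, $k_1$ in phase II) is nonzero and positive definite, so it has a strict maximum at $0$. This maximum exceeds the supremum of the other. Hence, for each $\omega$,
$$z_1\int e^{\Gamma*\nu}k_1^j\,dy-z_2\int e^\Gamma k_2^j\,dy\ne0\quad\text{for large }j,$$
and the analytic function $\lambda\mapsto I_\lambda(\omega)$ does not vanish identically.

Take $\omega_0$ from Proposition \ref{local}(c) and fix $\lambda$ with $I_\lambda(\omega_0)\ne0$. Choose a test functional $\Phi\ge0$ that depends only on $(h,\phi)$ and has $\Phi(\omega_0)>0$. Choose it so that on $\{\Phi>0\}$ we have $|I_\lambda|\ge c$, and $|h|\le C$ on a large fixed ball. Since $\Lambda(\Phi)>0$, there are events $\mathcal A_t\in\F_s$ with $\liminf\mmp(\mathcal A_t)>0$ and $\F_s$-measurable points $x^*\in[0,1]^d$ such that $\Phi(\omega_{s,x^*})>0$ on $\mathcal A_t$.

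Let $N$ be the integral of $(X_{s+1}-X_s)(x^*+e^{-s}\cdot)$ against $\delta_0$ in phase I and against $\nu$ in phase II. Apply the Cameron--Martin formula conditionally on $\F_s$. It shows that the law of $T_t(f)$ under $\E(\lambda N)\,d\mmp$ is the law of $T_t(f)+J_t$ under $\mmp$, where
$$
J_t:=\big[W_t\big(g_1(e^s(\cdot-x^*))\big)-W\big(g_2(e^s(\cdot-x^*))\big)\big]/b_t
$$
and the second term is absent in phase II. The density $\E(\lambda N)$ is bounded in $L_2$. Hence $T_t(f)+J_t\to0$, and so $J_t\to0$, in probability.

On $\mathcal A_t$ we have $\me[|J_t|^q|\F_s]\le C$ for some $q>1$. For the first term this follows from \eqref{loc} with $q=2$. The second term equals, by scaling, $W'(e^\Gamma g_2)$ for a copy $W'$ of $W$ that is independent of $\F_s$, and Case A applies to it. Therefore $\me[|J_t|;\mathcal A_t]\to0$. But by \eqref{loc}, $\me[J_t|\F_s]=I_\lambda(\omega_{s,x^*})+o(1)$ uniformly on $\mathcal A_t$. This is a contradiction.

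\medskip\noindent{\sc Step 4}. \emph{General fields.}

\smallskip\noindent
Only the convolution scheme is concerned. Fix a compact $\mathcal K\subset\D$ that supports all test functions, and a star field $X^\star$ with correction term $L^\star$ in \eqref{cov}. We split the kernel as in \cite{JSW}.

After multiplication by a smooth symmetric cutoff equal to $1$ near $\mathcal K\times\mathcal K$, the kernel $L-L^\star$ lies in $H^\sigma(\mr^{2d})$. Its spectral expansion $\sum_j\lambda_j\varphi_j\otimes\varphi_j$ then satisfies $\sum_j\lambda_j^2\|\varphi_j\|_{H^\sigma}^2<\infty$. So its positive and negative parts lie in $H^\sigma(\mr^{2d})$ and are H\"older continuous. They are the covariances of continuous Gaussian fields $G_+$ and $G_-$, which are smooth if $L$ is smooth. Near $\mathcal K$,
$$
X+G_-\ \overset d=\ X^\star+G_+ ,
$$
with independent summands on each side.

It thus suffices to prove the following. Let $G$ be an independent centered Gaussian field that is continuous, and smooth in phase I. Then \eqref{bound} and \eqref{conv} hold for $X$ if and only if they hold for $\wt X:=X+G$, with the same $\Psi$.

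Let $\wt Y:=Y+G'$, where $G'$ is an independent copy of $G$. Put
$$g:=\E(\gamma G+i\beta G'),\qquad g_t:=\E\big((\gamma G+i\beta G')*\rho_{e^{-t}}\big).$$
Then $\wt W_t(f)=W_t(fg_t)$. Moreover $\sup_{\mathcal K}|g_t-g|$ tends to $0$ in every $L_q$, and in phase I it is $O(e^{-2t})=o(|b_t|)$ in every $L_q$.

Suppose that \eqref{bound} holds for $X$, and condition on $(G,G')$. In phase II, $\wt T_t(f)=T_t(fg_t)$. In phase I, \eqref{bound} at one fixed $t$ gives $\|W(f)\|_p\le C\|f\|_\infty$. Hence $\wt W(f)=W(fg)$ exists, and
$$\wt T_t(f)=T_t(fg_t)+W(f(g_t-g))/b_t.$$
In both phases \eqref{bound} follows for $\wt X$, and
\begin{equation}\label{tr}
\wt T_t(f)-T_t(fg)\to0\quad\text{in probability}.
\end{equation}

Conversely, suppose that \eqref{bound} holds for $\wt X$. In phase I we have $W_t(f)=\me[\wt W_t(f)|X,Y]$. Jensen's inequality with $1\le p<\vth$ then gives the existence of $W$ and \eqref{bound} for $X$. In phase II put
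$$N_t:=\sup_{\|f\|_\infty\le1}\|T_t(f)\|_p^{p\wedge1},$$
which is finite for each $t$. From $T_t(f)=\wt T_t(f)-T_t(f(g_t-1))$ and independence,
$$
N_t\le C+\big\|\sup\nolimits_{\mathcal K}|g_t-1|\big\|_p^{p\wedge1}\,N_t .
$$
If $G$ is replaced by $G/\sqrt j$ with $j$ large, the factor in front of $N_t$ is at most $1/2$ for all large $t$, so that $N_t\le2C$. Now $G$ is distributed as a sum of $j$ independent copies of $G/\sqrt j$. Removing them one at a time proves \eqref{bound} for $X$.

It remains to transfer \eqref{conv}. We have $\wt\ell=\ell+\Var G$ and, by Proposition \ref{crit}, $\wt\mu=\E(aG)\mu$. Hence \eqref{scal} gives
\begin{equation}\label{match}
\int\Psi(fe^{-\zeta\wt\ell})\,e^{d\wt\ell}\,d\wt\mu=\int\Psi(fg\,e^{-\zeta\ell})\,e^{d\ell}\,d\mu .
\end{equation}
If \eqref{conv} holds for $X$, condition on $(G,G')$ and use \eqref{tr} and \eqref{match} to obtain it for $\wt X$.

Suppose instead that \eqref{conv} holds for $\wt X$. Given $f$ and $\eta>0$, choose a $(G,G')$-measurable random test function $f_\eta$ that takes countably many values and satisfies $\|f_\eta-f/g\|_\infty\le\eta$. Since $V$ is arbitrary, we may apply \eqref{conv} for $\wt X$, \eqref{tr} and \eqref{match} on each event where $f_\eta$ is constant. This gives \eqref{conv} for $X$ with $f_\eta g$ in place of $f$. By \eqref{bound}, applied conditionally on $(G,G')$, $\|T_t(f_\eta g)-T_t(f)\|_p\le C\eta$. Letting $\eta\to0$ gives \eqref{conv} for $X$ and completes the proof of both theorems. \qed

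\end{document}
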